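\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage[hidelinks]{hyperref}
\usepackage[textwidth=480pt,textheight=650pt,centering]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Zd}{\mathbb Z^d}
\newcommand{\Td}{\mathbb T^d}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathds 1}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Long-range spin models have random walk correlation functions\\ in every dimension}
\author{Claude}
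\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Ising, $O(N)$, Potts and other bounded spin models on $\Zd$ with reflection positive couplings of order $|x|^{-(d+\alpha)}$, such as the pure power law. For $0<\alpha<\min\{2,d\}$, we prove that the two-point function is, away from the origin, exactly a constant multiple of the Green function of a random walk. There is no small parameter, the dimension may be below the upper critical dimension, and all bounds are uniform through the critical point. For $O(N)$ models with $N\le4$ and $d\ge3$, the result extends to $\alpha<3$. We also prove matching near-critical bounds of order $\min\{|x|^{\alpha-d},\chi^2|x|^{-d-\alpha}\}$, where $\chi$ is the susceptibility, for $N\le 4$ when $\alpha<1$, and for the Ising model when $\alpha<2$ and $d\ge2\alpha$. The proofs replace the convergence of the lace expansion by the reflection positivity of the lace function.
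\end{abstract}

\section{Introduction and results}

\subsection{Introduction}

An Ising or $O(N)$ model on $\Zd$ with couplings $J(x)$ of order $|x|^{-(d+\alpha)}$ has upper critical dimension $d_c=2\min\{\alpha,2\}$. Above $d_c$, and in the presence of a small parameter, the two-point function $G$ can be compared with a random walk Green function. This is done by the lace expansion in \cite{CS15} for the long-range Ising model, and by a random walk method in \cite{DMPS26} for several short-range models. Liu \cite{Liu25} found that the comparison can be an identity. For sufficiently spread-out percolation, Ising model and self-avoiding walk with $\alpha\le2$, above their upper critical dimensions, he proved that
\begin{equation}\label{eq:intro}
G(x)=A\,S_\mu(x),\qquad S_\mu=\sum_{n\ge0}\mu^nP^{*n},
\end{equation}
for some probability distribution $P$. For $\alpha<2$ he deduced the near-critical estimate
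\begin{equation}\label{eq:near}
G(x)\asymp\frac1{|x|^{d-\alpha}}\min\Big\{1,\frac{\chi^2}{|x|^{2\alpha}}\Big\}\qquad(x\ne0),
\end{equation}
where $\chi=\sum_xG(x)$.

The reason for \eqref{eq:intro} in \cite{Liu25} is that the interaction is weak. The \emph{lace function} $\Pi$ in the equation
\begin{equation}\label{eq:lace}
G=\delta+\beta J*G+\Pi*G
\end{equation}
is much smaller than $J$, so $\beta J+\Pi$ is positive away from the origin and can serve as a step distribution. Below $d_c$ this reason is absent. The function $\Pi$ is expected to be at least as large as $J$, and no convergent expansion for it is known. Nevertheless, the critical two-point function is predicted \cite{Sak73} to keep the random walk decay $|x|^{\alpha-d}$ until $\alpha$ reaches a crossover value, beyond which the nearest-neighbour exponents take over. For spin models, this decay was obtained slightly below $d_c$ at weak coupling in \cite{LSW17}, and non-perturbative bounds for the Ising model are given in \cite{Pani24}. For percolation, critical and near-critical estimates in the long-range regime are proved in \cite{Hutc25}. These works give estimates, and not an identity such as \eqref{eq:intro}.

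We show that, for spin models, neither high dimension nor a small parameter is needed for \eqref{eq:intro}. If $J$ is reflection positive and $\alpha<\min\{2,d\}$, then \eqref{eq:intro} holds for all $x\ne0$, with bounds that are uniform in the temperature. For the Ising model it holds on $\Z^3$ for all $\alpha<3$. This range contains the mean-field regime, the whole interacting long-range regime, and an interval in which the model is predicted to lie in the universality class of the nearest-neighbour model. We also prove \eqref{eq:near} for the Ising model whenever $\alpha<1$, or $\alpha<2$ and $d\ge2\alpha$. For power-law couplings this covers the Ising case of \eqref{eq:near} in \cite{Liu25} with no spread-out assumption, and it adds the dimension $d=d_c$ and the non-classical range $\frac12<\alpha<1$ of the Ising chain.

Two facts drive the proof. The first is that $\Pi$ is itself reflection positive. The second is that reflection positivity in both coordinate and diagonal hyperplanes forces approximate rotation invariance. The second mechanism appears in the recent work of Qiu \cite{Qiu26} (see also \cite{Rot26}), and we do not claim it as new. We need it with an error term small enough to be beaten by the tail of $J$, and we include a proof of that form.

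\smallskip\noindent\textbf{Notation.}
The relation $f\lesssim g$ stands for $f\le Cg$, and $f\asymp g$ for $f\lesssim g\lesssim f$. The inverse temperature $\beta$ ranges over a fixed compact interval in $(0,\infty)$. Constants may depend on this interval, on $d$, $J$ and the single-spin measure, on exponents named $\eps$ or $\zeta$, and on the order of a derivative. They do not depend on $\beta$ or on the state. The Euclidean norm is $|x|$, the coordinate vectors are $e_i$, and $\wedge,\vee$ denote minimum and maximum. We set $\hat f(k)=\sum_xf(x)e^{ik\cdot x}$ for $k\in\Td=[-\pi,\pi]^d$.

\subsection{The models}

A \emph{mirror} is a hyperplane $\{x_i=m/2\}$ or $\{x_i\pm x_j=m\}$, with $m\in\Z$ and $i\ne j$. Given a mirror, $\theta$ denotes the reflection in it, and $H$ the set of lattice points lying strictly on one side. A function $F$ is \emph{reflection positive} if the matrix $(F(x-\theta y))_{x,y\in H}$ is positive semidefinite for every mirror. This condition does not involve $F(0)$.

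\begin{assumption}\label{ass:J}
Let $\alpha>0$ and $d>\alpha\wedge2$. The coupling $J$ is a probability distribution on $\Zd\setminus\{0\}$. It is invariant under permutations and sign changes of the coordinates, it is reflection positive, and $J(x)\asymp|x|^{-(d+\alpha)}$.
\end{assumption}

The main example is $J(x)=\mathrm{const}\,|x|^{-(d+\alpha)}$. This is a multiple of $\int_0^\infty t^{\alpha/2}Y_t(x)\,dt$, where $Y_t$ is the kernel of $(t-\Delta)^{-1}$ on $\R^d$, and $Y_t$ is reflection positive in every hyperplane; see \cite{FILS78}.

Let $\nu$ be a probability measure on the closed unit ball of $\R^N$, and let the boundary spin $\bar\sigma$ be a point of that ball. We write $s_x$ for the first component of the spin $\sigma_x$, and we suppose that it is not $\nu$-a.s.\ constant. For finite $\Lambda\subset\Zd$, let $\langle\cdot\rangle_\Lambda$ be the probability measure proportional to
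\begin{equation}
\exp\Big\{\frac\beta2\sum_{x,y\in\Lambda}J(x-y)\,\sigma_x\cdot\sigma_y+\beta\sum_{x\in\Lambda,\,y\notin\Lambda}J(x-y)\,\sigma_x\cdot\bar\sigma\Big\}\prod_{x\in\Lambda}\nu(d\sigma_x).
\end{equation}
An external field can be included in $\nu$. By the \emph{$O(N)$ model} we mean the case where $\nu$ is uniform on the unit sphere and $\bar\sigma=0$. The \emph{Ising model} is the $O(1)$ model.

\begin{assumption}\label{ass:G}
Either $N=1$, or both $\nu$ and $\bar\sigma$ are invariant under a sign change of the first component. The covariance $\langle s_x;s_y\rangle_\Lambda$ converges to a limit $G(x-y)$ along every sequence $\Lambda\uparrow\Zd$, and $G(x)\to0$ as $|x|\to\infty$.
\end{assumption}

We allow the susceptibility $\chi=\sum_xG(x)$ to be infinite, in which case $\chi^{-1}=0$. The convergence and decay in Assumption~\ref{ass:G} hold whenever the Gibbs measure is unique. By monotonicity, they hold for the Ising, XY and Potts models with free boundary condition when $\beta<\beta_c=\sup\{\beta:\chi<\infty\}$. They also hold for $\pm1$ spins with plus boundary condition, at any temperature and in any field. For $O(N)$ models with $N\ge3$ they remain a hypothesis.

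All our results apply also to pointwise limits of functions $G$ obeying Assumption~\ref{ass:G}, and in particular to the limit $\beta\uparrow\beta_c$; see Remark~\ref{rmk:limit}. Assumptions~\ref{ass:J} and~\ref{ass:G} are in force from now on.

\subsection{Main results}

The first two theorems concern the following ranges of $\alpha$:
\begin{equation}\label{eq:range}
0<\alpha<2\quad\text{(any model)},\qquad\qquad 2\le\alpha<3\quad\text{($O(N)$ model, $N\le4$)}.
\end{equation}

\begin{theorem}\label{thm:RW}
Assume \eqref{eq:range}. There is a constant $\kappa\ge0$ with the following property. For each $\beta$ there are $A\asymp1$, $\mu\in(0,1]$, and a symmetric probability distribution $P$ on $\Zd\setminus\{0\}$ with $P\gtrsim J$, such that
\begin{equation}\label{eq:RW}
G(x)+\kappa\,\delta_{0,x}=A\,S_\mu(x)\quad(x\in\Zd),\qquad\qquad 1-\mu=\frac A{\chi+\kappa}.
\end{equation}
In particular, $G(x)=AS_\mu(x)$ for every $x\ne0$. If $d=1$, we can take $\kappa=0$.
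\end{theorem}

The proof also identifies the walk at large distances. A \emph{complete Bernstein function} is a function
\begin{equation}\label{eq:CBF}
\Phi(u)=\Phi(0)+bu+\int_{(0,\infty)}\frac u{u+t}\,\rho(dt)
=\Phi(0)+bu+\int_0^\infty(1-e^{-\tau u})\,\ell(\tau)\,d\tau,
\end{equation}
finite for $u>0$, where $\Phi(0),b\ge0$, $\rho$ is a positive measure, and $\ell(\tau)=\int te^{-t\tau}\rho(dt)$. The operator $-\Phi(-\Delta)$ generates a subordinate Brownian motion on $\R^d$.

\begin{theorem}\label{thm:KL}
Assume \eqref{eq:range}. Let $0<\zeta<2-\alpha$ in the first case, and $0<\zeta<3-\alpha$ in the second. For each $\beta$ there is a complete Bernstein function $\Phi$ with $\Phi(0)=0$ such that the kernel $\mathsf G$ of $(\chi^{-1}+\Phi(-\Delta))^{-1}$ satisfies, for $x\ne0$,
\begin{equation}\label{eq:KL}
G(x)=\mathsf G(x)\big(1+O(|x|^{-\zeta})\big),\qquad\qquad
G(x)\gtrsim\frac{J(x)}{(\chi^{-1}+\Phi(|x|^{-2}))^2}.
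\end{equation}
The step distribution in Theorem~\ref{thm:RW} obeys $P(x)\lesssim|x|^{-d}\Phi(|x|^{-2})$. Moreover, \eqref{eq:lace} holds with a summable function $\Pi$, and $\beta J(x)+\Pi(x)\gtrsim J(x)$ for all $|x|\ge r_0$, where $r_0$ is a constant.
\end{theorem}

The error in \eqref{eq:KL} is relative, and it is uniform over distances below, at and beyond the correlation length. No critical exponent is assumed to exist.

We will see that $\Phi(u)\gtrsim u^{\alpha/2}$ for $u\le1$, which is the infrared bound. For $\alpha<2$, the reverse inequality expresses that the model is in its long-range regime. In the following cases we prove it.

\begin{theorem}\label{thm:near}
Consider one of the following:
\begin{enumerate}
\item[(a)] the $O(N)$ model with $N\le4$, $0<\alpha<1$ and $d\ge1$;
\item[(b)] the Ising model with $\beta\le\beta_c$, $1\le\alpha<2$ and $d\ge2\alpha$, with $J(x)$ a non-increasing function of $|x|>0$.
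\end{enumerate}
Then $P\asymp J$, and the near-critical estimate \eqref{eq:near} holds.
\end{theorem}

\begin{remark}
We state what is not proved. For $d\ge2$ we do not know whether $\kappa=0$ is possible; by Theorem~\ref{thm:KL} this is a question about the signs of boundedly many values of $\beta J+\Pi$. We do not locate the crossover value of $\alpha$. The method needs reflection positivity, so it does not apply to percolation, to self-avoiding walk, or to the general couplings of \cite{Liu25}.
\end{remark}

\subsection{Strategy of proof}

Let $\Gamma$ be the convolution inverse of $G$, so that $\Pi=\delta-\beta J-\Gamma$. The identity \eqref{eq:intro} says that $\Gamma(x)\le0$ for $x\neq0$. In Section~\ref{sec:RP} we prove that $\Pi$ is reflection positive. This gives $-\Gamma\ge\beta J$ on the coordinate axes and settles the case $d=1$. (In one dimension, the weaker statement $\Gamma\le0$ is an analogue of Kaluza's theorem on reciprocal power series \cite{Kalu28}.)

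In Section~\ref{sec:Fourier} we show that
\begin{equation}
\hat\Gamma(k)=\chi^{-1}+\Phi(|k|^2)\big(1+O(|k|^2)\big).
\end{equation}
The radial term has a negative kernel, and the reflection positivity of $\Pi$ shows that this kernel is at least of order $J$ in absolute value. The error term has a kernel of order at most $|x|^{-d-2+\eps}\Phi(|x|^{-2})$. So, as in \cite{Liu25}, the tail of $J$ absorbs a term of unknown sign. The difference is that it has to absorb only the anisotropic part of $\Pi$, however large $\Pi$ is.

This leaves a bounded set of points $x$. To handle them we add $\kappa\delta$ to $G$, a device known in the theory of inverse $M$-matrices \cite{JS07}. It replaces $-\Gamma$ by a multiple of the resolvent $(\Gamma+\kappa^{-1}\delta)^{-1}$. For large $\kappa$, the resolvent is close to $G$ at short distances and hence positive there. At long distances we compare it with its radial counterpart, uniformly in $\kappa$. This is done in Section~\ref{sec:RW}. The upper bounds on $\Phi$ needed for $\alpha\ge2$ and for Theorem~\ref{thm:near} are proved in Section~\ref{sec:near}.

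\section{Reflection positivity}\label{sec:RP}

\subsection{Inequalities for the two-point function}

For $f,g\in\ell^1(\Zd)$, write $G(f,g)=\sum_{x,y}f(x)g(y)G(x-y)$, $s(f)=\sum_xf(x)s_x$ and $\theta f=f\circ\theta$. Let $(f,g)$ be the $\ell^2$ inner product. Given a mirror, let $K$ be the positive semidefinite matrix $K_{xy}=\beta J(x-\theta y)$ indexed by $H$. Functions on $H$ are extended by zero.

\begin{proposition}\label{prop:input}
There is a constant $c_0>0$ such that the following hold.
\begin{enumerate}
\item[(i)] $c_0J\le G\le1$, and $G(f,f)\ge c_0(f,f)$.
\item[(ii)] $G(f,\theta f)\ge0$ if $f$ is supported on the union of $H$ and the mirror.
\item[(iii)] Let $f=\theta f$ and $a:H\to\R$ have finite support, and put $g=f\1_H+2Ka$. Then
\begin{equation}\label{eq:key}
G(g-\theta g,\,g-\theta g)\le G(f,f)+4(a,Ka).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to work in a large finite $\Lambda$, since the covariances are bounded by $1$ and $Ka\in\ell^1$.

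(i) The conditional law of one or two spins, given the others, has a density with respect to $\nu$ or $\nu\otimes\nu$ that is bounded above and below.

Suppose first that $N=1$. Let $(s_0,s_x)$ and $(s_0',s_x')$ be independent samples from the conditional law, and put $X=(s_0-s_0')(s_x-s_x')$. Exchanging $s_x$ and $s'_x$ shows that the conditional covariance is
\[
\tfrac12\E X=\tfrac14\E\big[X(1-e^{-\beta J(x)X})\big]\gtrsim J(x).
\]
The conditional means of $s_0$ and $s_x$ are increasing functions of the other spins, so their covariance is non-negative by the FKG inequality. Thus $G\gtrsim J$. In the symmetric case, condition on all $|s_y|$ and on all the other components. The signs then form an Ising ferromagnet in zero field, and Griffiths' inequality gives $\langle s_0s_x\rangle_\Lambda\ge\langle|s_0s_x|\tanh(\beta J(x)|s_0s_x|)\rangle_\Lambda\gtrsim J(x)$.

Next, let $m_x$ be the conditional mean of $s_x$ given the other spins, and let $\epsilon_x=s_x-m_x$. Then $\langle\epsilon_x\rangle_\Lambda=0$ and $\langle\epsilon_xs_y\rangle_\Lambda=v_x\delta_{x,y}$ with $v_x\asymp1$. For $x\ne y$, the oscillation of $m_y$ in $\sigma_x$ is $O(J(x-y))$, so $|\langle\epsilon_x\epsilon_y\rangle_\Lambda|=|\langle\epsilon_xm_y\rangle_\Lambda|\lesssim J(x-y)$. Hence $F=\sum_xf(x)\epsilon_x/v_x$ satisfies $\langle F;s(f)\rangle_\Lambda=(f,f)$ and $\langle F^2\rangle_\Lambda\lesssim(f,f)$. The Cauchy--Schwarz inequality gives $\Var s(f)\gtrsim(f,f)$.

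(ii)--(iii) Take $\Lambda=\theta\Lambda$, restrict $K$ to $\Lambda\cap H$, and let $W=K^{1/2}$. For $x\in\Lambda\cap H$ put $\sigma^+_x=\sigma_x$ and $\sigma^-_x=\sigma_{\theta x}$. With $Z$ an independent standard Gaussian vector in $(\R^N)^{\Lambda\cap H}$, define
\[
Y=W(\sigma^++\sigma^-)+Z.
\]
The two halves interact through the factor $e^{(\sigma^+,K\sigma^-)}$. In the joint density of $(\sigma,Y)$, this factor is cancelled by the cross term of $e^{-|Y-W(\sigma^++\sigma^-)|^2/2}$. So $\sigma^+$ and $\sigma^-$ are independent and identically distributed given the $\sigma$-algebra $\mathcal F$ generated by $Y$ and the spins on the mirror. In (ii), the covariance of $s(f)$ and $s(\theta f)$ is therefore $\Var\E[s(f)\,|\,\mathcal F]\ge0$.

For (iii), let $f_0$ be the restriction of $f$ to the mirror, and let $Y^1,Z^1$ denote first components. The variable $s(g)-s(\theta g)$ has conditional mean zero, and the same conditional variance as $s(g)+s(\theta g)$. Adding an $\mathcal F$-measurable term does not change a conditional variance, so
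\[
\Var\big(s(g)-s(\theta g)\big)\le\Var\big(s(g)+s(\theta g)+s(f_0)-2(Wa,Y^1)\big)=\Var\big(s(f)-2(Wa,Z^1)\big).
\]
The right-hand side equals $\Var s(f)+4(a,Ka)$.
\end{proof}

\subsection{Spectral representation}

A \emph{Stieltjes function} has the form $b+\int_{[0,\infty)}(u+t)^{-1}\rho(dt)$, with $b\ge0$ and $\rho\ge0$. We use three facts from \cite[Chapters~2, 6, 7]{SSV12}. A finite pointwise limit of Stieltjes functions on an interval is the restriction of a Stieltjes function. A non-zero function is Stieltjes if and only if its reciprocal is complete Bernstein. A non-zero complete Bernstein function has a holomorphic logarithm on $\C\setminus(-\infty,0]$, whose imaginary part lies between $0$ and $\arg u$. We also note from \eqref{eq:CBF} that
\begin{equation}\label{eq:scaling}
1\le\frac{\Phi(tu)}{\Phi(u)}\le t\quad(t\ge1),\qquad\qquad u^j|\Phi^{(j)}(u)|\le j!\,\Phi(u).
\end{equation}

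A \emph{root} is a vector $\pm e_i$ or $\pm e_i\pm e_j$ with $i\ne j$. For every $k\in\Td\setminus\{0\}$, there is a basis of $\R^d$ made of roots $e$ with
\begin{equation}\label{eq:basis}
\operatorname{dist}(k\cdot e,2\pi\Z)\ge\tfrac12\|k\|_\infty.
\end{equation}
Indeed, take $e_i$ with $|k_i|=\|k\|_\infty$; for $j\ne i$, take $e_j$ if $|k_j|\ge|k_i|/2$, and $e_i+e_j$ otherwise.

The next statement is a version of the usual transfer matrix representation \cite{Soka82,Pani24}. We prove it because we need it on every line, including when $\chi=\infty$.

\begin{proposition}\label{prop:spec}
The Fourier transform of $G$ is an integrable function $\hat G\ge c_0$, smooth on $\Td\setminus\{0\}$. Let $e$ be a root and let $q\perp e$.
\begin{enumerate}
\item[(a)] If $|e|^2=1$, then $\hat G(q+pe)$ is a Stieltjes function of $4\sin^2(p/2)$, for $0<p<2\pi$.
\item[(b)] If $|e|^2=2$, then $\cos^2(p/2)\,\hat G(q+pe)$ is a Stieltjes function of $\tan^2(p/2)$, for $0<p<\pi$.
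\end{enumerate}
\end{proposition}

\begin{proof}
By Bochner's theorem, $\hat G$ is a finite positive measure. Let $x^\perp$ be the projection of $x$ on $e^\perp$. For $t>0$ and $j\in\Z$, put
\[
g(j)=\sum_{x:\,x\cdot e=j}G(x)\,e^{iq\cdot x-t|x^\perp|^2}.
\]
This sequence is real and even, and it tends to zero. For $y\in e^\perp$ we can write $e^{iq\cdot y-t|y|^2}=\int_{e^\perp}w(y+y')\overline{w(y')}\,dy'$, where $w$ is a modulated Gaussian. Apply Proposition~\ref{prop:input}(ii), for the mirror $e^\perp$, to the real and imaginary parts of $f(x)=c_{x\cdot e}\,w(x^\perp+y')$, where $(c_j)_{j\ge0}$ is a finite real sequence. Integrating $y'$ over a fundamental domain of $\Zd\cap e^\perp$ gives $\sum_{i,j\ge0}c_ic_jg(i+j)\ge0$. By Hamburger's theorem,
\begin{equation}\label{eq:moment}
g(j)=\int_{(-1,1)}\lambda^{|j|}\varrho(d\lambda)
\end{equation}
for a positive measure $\varrho$. If $|e|^2=1$, the mirror $\{x\cdot e=-\frac12\}$ also gives $\sum c_ic_jg(i+j+1)\ge0$, so $\varrho$ lives on $[0,1)$.

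On the set $\{k\cdot e\notin2\pi\Z\}$, the Fourier transform of $G(x)e^{-t|x^\perp|^2}$ is therefore the function $\hat G_t(q+pe)=\int\mathcal P_\lambda(p)\,\varrho(d\lambda)$, where
\begin{equation}\label{eq:Poisson}
\mathcal P_\lambda(p)=\frac{1-\lambda^2}{|1-\lambda e^{ip}|^2}
=\frac{1-\lambda^2}{(1-\lambda)^2+4\lambda\sin^2\frac p2}
=\frac{(1-\lambda^2)\cos^{-2}\frac p2}{(1-\lambda)^2+(1+\lambda)^2\tan^2\frac p2}.
\end{equation}
The first formula shows that $|\partial_e^j\hat G_t|\le C_j\hat G_t$ on compact subsets of this set, uniformly in $t$. Letting $t\to0$, we find that every $\partial_e^j\hat G$ is locally a measure there. By \eqref{eq:basis}, near any $k\ne0$ there is, for each $j$, an elliptic operator $\sum_e\partial_e^{2j}$ that maps $\hat G$ to a measure. So $\hat G$ is smooth away from $0$. It has no atom at $0$, because $G(x)\to0$. Proposition~\ref{prop:input}(i) gives $\hat G\ge c_0$.

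Finally, $\hat G_t(q+pe)$ is a Gaussian average of $\hat G$ over a hyperplane at positive distance from $2\pi\Zd$, so it converges to $\hat G(q+pe)$. Claims (a) and (b) now follow from the last two formulas in \eqref{eq:Poisson}.
\end{proof}

\subsection{The lace function}

Since $1/\hat G$ is bounded, we can define $\Gamma\in\ell^2(\Zd)$ by $\hat\Gamma=1/\hat G$. We set $\Pi=\delta-\beta J-\Gamma$.

\begin{proposition}\label{prop:Pi}
The function $\Pi$ is reflection positive.
\end{proposition}

\begin{proof}
For $h$ of finite support,
\begin{equation}\label{eq:Legendre}
\Gamma(h,h)=\sup_{f\in\ell^1}\big\{2(h,f)-G(f,f)\big\},
\end{equation}
and $f$ may be restricted to have finite support. Indeed, $\Gamma(h,h)$ exceeds the expression in braces by $(2\pi)^{-d}\int|\hat f-\hat h/\hat G|^2\hat G\,dk$, and trigonometric polynomials are dense in $L^2(\hat G\,dk)$.

Let $a,f,g$ be as in Proposition~\ref{prop:input}(iii). Then $(a-\theta a,g-\theta g)=(a+\theta a,f)+4(a,Ka)$. By \eqref{eq:Legendre} and \eqref{eq:key},
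\[
\Gamma(a-\theta a,a-\theta a)\ge2(a+\theta a,f)-G(f,f)+4(a,Ka).
\]
For $h=a+\theta a$, concavity allows the supremum in \eqref{eq:Legendre} to be taken over $f=\theta f$. Hence
\[
-4\Gamma(a,\theta a)=\Gamma(a-\theta a,a-\theta a)-\Gamma(a+\theta a,a+\theta a)\ge4(a,Ka).
\]
This is the inequality $\Pi(a,\theta a)\ge0$.
\end{proof}

\section{The two-point function in Fourier space}\label{sec:Fourier}

Since $G\ge0$, we have $\sup\hat G=\chi$. Put
\begin{equation}
\psi(k)=\frac1{\hat G(k)}-\frac1\chi,\qquad L(k)=\log\psi(k)\qquad(k\in\Td\setminus\{0\}).
\end{equation}
Then $0<\psi\le1/c_0$, where the strict inequality uses $G(e_i)>0$. By Proposition~\ref{prop:spec}(a), there is a complete Bernstein function $\Phi$ such that
\begin{equation}\label{eq:Phi}
\psi(pe_1)=\Phi\big(4\sin^2(p/2)\big).
\end{equation}
This is the function of Theorem~\ref{thm:KL}. Note that $\Phi(1)\le1/c_0$.

\begin{lemma}\label{lem:line}
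Let $e$ be a root, and let $k\in\R^d$ satisfy $0<k\cdot e<2\pi$. Then $z\mapsto L(k+ze)$ extends holomorphically to the strip $\{0<\Re(k+ze)\cdot e<2\pi\}$, where $|\Im L|\le\pi$. Moreover,
\begin{equation}\label{eq:symbol}
|\partial^\gamma L(k)|\lesssim|k|^{-|\gamma|}\qquad(k\in\Td\setminus\{0\},\ |\gamma|\ge1).
\end{equation}
\end{lemma}

\begin{proof}
Parametrise the line as $q+pe$ with $q\perp e$. If $|e|^2=1$, then $\psi$ is a complete Bernstein function of $4\sin^2(p/2)$, and this variable avoids $(-\infty,0]$ when $0<\Re p<2\pi$.

If $|e|^2=2$, let $u=\tan^2(p/2)$, which avoids $(-\infty,0]$ when $0<\Re p<\pi$. By Proposition~\ref{prop:spec}(b), $(1+u)/\hat G$ is complete Bernstein in $u$. Its constant and linear coefficients in \eqref{eq:CBF} are the limits of $1/\hat G$ as $p\to0$ and $p\to\pi$, so both are at least $\chi^{-1}$. Hence $(1+u)\psi$ is complete Bernstein. The formula $L=\log((1+u)\psi)-\log(1+u)$ gives the extension, since both terms have imaginary part between $0$ and $\arg u$.

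A bound on the imaginary part of a holomorphic function controls its derivatives. So $|\partial_e^jL(k)|\lesssim\operatorname{dist}(k\cdot e,2\pi\Z)^{-j}$ for $j\ge1$. Now use the basis \eqref{eq:basis} on a ball of radius $c|k|$ around $k$, and rescale this ball to unit size. There, $L-L(k)$ and each $\sum_e\partial_e^{2j}L$ are bounded. Interior elliptic estimates give \eqref{eq:symbol}.
\end{proof}

The following is the form of rotation invariance that we need; compare \cite{Qiu26}.

\begin{lemma}\label{lem:iso}
Let $D(k)=L(k)-\log\Phi(|k|^2)$. Then $|D(k)|\lesssim|k|^2$, and for every $\eps>0$,
\begin{equation}\label{eq:D}
|\partial^\gamma D(k)|\lesssim|k|^{2-\eps-|\gamma|}\qquad(0<|k|\le1).
\end{equation}
In particular, $\psi(k)\asymp\Phi(|k|^2)$ on $\Td\setminus\{0\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:scaling}, \eqref{eq:Phi} and \eqref{eq:symbol}, it suffices to treat small $|k|$. Suppose that $d\ge2$. Fix $k_3,\dots,k_d$ and a small $r>0$, and let
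\[
f(\vartheta)=L(r\cos\vartheta,r\sin\vartheta,k_3,\dots,k_d).
\]
This function has period $\pi/2$. We show that its oscillation is $O(r^2)$.

The map $t(z)=\log\tan(z/2)$ sends $\{0<\Re z<\pi\}$ conformally onto $\{|\Im t|<\pi/2\}$, and $(0,\pi)$ onto $\R$. By Lemma~\ref{lem:line} for the roots $e_1,e_2$, and by Lemma~\ref{lem:tube}, the function $L$ extends holomorphically in $(k_1,k_2)$ to the region
\begin{equation}\label{eq:tube}
|\Im t(k_1)|+|\Im t(k_2)|<\pi/2,
\end{equation}
with $|\Im L|\le\pi$. For small $z$ we have $\Im t(z)=\arg z+O(|z|^2)$. If $\vartheta=\vartheta_1+i\vartheta_2$ with $\frac\pi{16}<\vartheta_1<\frac{7\pi}{16}$, then $\cos\vartheta$ and $\sin\vartheta$ have positive real parts and arguments of opposite signs, and
\[
|\arg\cos\vartheta|+|\arg\sin\vartheta|=|\arg\tan\vartheta|=\arctan\frac{\sinh2|\vartheta_2|}{\sin2\vartheta_1}\le\frac\pi2-ce^{-2|\vartheta_2|}.
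\]
The terms $O(|z|^2)$ are $O(r^2e^{2|\vartheta_2|})$. So $(r\cos\vartheta,r\sin\vartheta)$ lies in the region \eqref{eq:tube} when $|\vartheta_2|\le B$, where $e^{4B}=c'r^{-2}$ and $c'$ is a small constant.

The same argument applies to the roots $e_1\mp e_2$. The corresponding coordinates $(k_1\mp k_2)/\sqrt2$ equal $r\cos(\vartheta+\frac\pi4)$ and $r\sin(\vartheta+\frac\pi4)$, so this covers $|\vartheta_1|<\frac{3\pi}{16}$. The two intervals overlap, and their union is longer than a period. Hence $f$ extends to a periodic holomorphic function on $\{|\Im\vartheta|\le B\}$, with $|\Im f|\le\pi$.

Write $f=\sum_jf_je^{4ij\vartheta}$, where $f_{-j}=\overline{f_j}$. The $j$th Fourier coefficient of $\Im f(\cdot+iB)$ has modulus $|f_j|\sinh(4|j|B)$, and this is at most $\pi$. Therefore $\sum_{j\ne0}|f_j|\lesssim e^{-4B}\lesssim r^2$, as claimed.

After $d-1$ such planar rotations, we obtain $L(k)=L(|k|e_1)+O(|k|^2)$. For $d=1$ this is trivial. Together with \eqref{eq:Phi} and \eqref{eq:scaling}, it gives $|D(k)|\lesssim|k|^2$. We also have $|\partial^\gamma D|\lesssim|k|^{-|\gamma|}$ for every $\gamma$, by \eqref{eq:symbol} and \eqref{eq:scaling}. On the rescaled ball of radius $|k|/2$ around $k$, the interpolation inequality $\|D\|_{C^j}\le C_M\|D\|_{C^0}^{1-j/M}\|D\|_{C^M}^{j/M}$ with $M$ large gives \eqref{eq:D}.
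\end{proof}

We return to $x$ space with the following standard estimate.

\begin{lemma}\label{lem:dyadic}
Let $w>0$ satisfy $w(tr)\le(t^{-a}\vee t^4)\,w(r)$ for all $t,r>0$, where $0\le a<d$. If $\hat E$ is a function, smooth on $\Td\setminus\{0\}$, with $|\partial^\gamma\hat E(k)|\lesssim w(|k|)|k|^{-|\gamma|}$ for all $\gamma$, then $|E(x)|\lesssim|x|^{-d}w(1/|x|)$ for $x\ne0$.
\end{lemma}

\begin{proof}
Use a smooth dyadic partition of unity. By integration by parts, the shell $|k|\asymp2^{-j}$ contributes $O\big(2^{-jd}w(2^{-j})\,[1\wedge(2^{-j}|x|)^{-d-5}]\big)$. The sum over $j$ is dominated by the terms with $2^j\asymp|x|$.
\end{proof}

\section{Proof of Theorems~\ref{thm:RW} and~\ref{thm:KL}}\label{sec:RW}

Let $h_\tau(x)=(4\pi\tau)^{-d/2}e^{-|x|^2/4\tau}$, and let $\ell$ be the non-increasing function associated with $\Phi$ by \eqref{eq:CBF}. Throughout this section, $0<\eps<1$.

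\subsection{The inverse of the two-point function}

\begin{lemma}\label{lem:Gamma}
For $x\ne0$,
\begin{equation}\label{eq:Gamma}
-\Gamma(x)=\int_0^\infty h_\tau(x)\,\ell(\tau)\,d\tau+O\big(|x|^{-d-2+\eps}\Phi(|x|^{-2})\big).
\end{equation}
Moreover, $\Gamma\in\ell^1(\Zd)$, $\sum_x\Gamma(x)=\chi^{-1}$, and $\Phi(0)=0$.
\end{lemma}

\begin{proof}
Away from the origin, the integral in \eqref{eq:Gamma} is the inverse Fourier transform on $\R^d$ of $-\Phi(|k|^2)$, and $\Gamma$ is the inverse transform on $\Td$ of $\psi$. Let $\phi$ be a smooth cutoff, equal to $1$ near $0$ and supported in $\{|k|<1\}$. The difference between the transforms of $\psi$ and $\Phi$ comes from three terms: $\phi\,\Phi\,(e^D-1)$, the function $(1-\phi)\psi$ on $\Td$, and the function $(1-\phi)\Phi$ on $\R^d$.

To the first term we apply \eqref{eq:D} and Lemma~\ref{lem:dyadic}, with $w(r)=r^{2-\eps}\Phi(r^2)$. The other two are smooth, and their derivatives of high order have $L^1$ norm $O(\Phi(1))$. So they contribute $O(\Phi(1)|x|^{-d-4})$, and $\Phi(1)\le|x|^2\Phi(|x|^{-2})$. This proves \eqref{eq:Gamma}.

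The integral in \eqref{eq:Gamma} is radially decreasing, and it is integrable at infinity because $\int(1\wedge\tau)\ell(\tau)d\tau<\infty$. So $\Gamma\in\ell^1$, and $\psi$ extends continuously to $0$. Since $\inf\psi=0$ and $\psi>0$ elsewhere, we have $\psi(0)=0$.
\end{proof}

Proposition~\ref{prop:Pi} enters through the next lemma.

\begin{lemma}\label{lem:ell}
We have $\ell(\tau)\gtrsim\tau^{-1-\alpha/2}$ for $\tau\ge1$. Consequently,
\begin{equation}\label{eq:IR}
\Phi(|k|^2)\gtrsim|k|^{\alpha\wedge2},\qquad\hat G(k)\lesssim|k|^{-(\alpha\wedge2)}\qquad(k\in\Td\setminus\{0\}).
\end{equation}
\end{lemma}

\begin{proof}
For a summable function $F$, put $\bar F(j)=\sum_{x:\,x_1=j}F(x)$. Let $F$ be $J$ or $\Pi$. We test reflection positivity in the mirrors $\{x_1=\frac12\}$ and $\{x_1=0\}$ on a function of $x_1$ times the indicator of a large transverse box. This shows that $(\bar F(i+j-1))_{i,j\ge1}$ and $(\bar F(i+j))_{i,j\ge1}$ are positive semidefinite. Hence $\bar F(j)=\int_{[0,1)}\lambda^{j-1}\rho_F(d\lambda)$ for $j\ge1$, with $\rho_F\ge0$. With $u=4\sin^2(p/2)$, it follows that
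\[
\Phi(u)=2\sum_{j\ge1}(\beta\bar J+\bar\Pi)(j)\,(1-\cos jp)=\int_{[0,1)}\frac{1+\lambda}{1-\lambda}\,\frac u{(1-\lambda)^2+\lambda u}\,(\beta\rho_J+\rho_\Pi)(d\lambda).
\]
We compare with \eqref{eq:CBF} and discard $\rho_\Pi$, to get
\begin{equation}\label{eq:ellJ}
\ell(\tau)\ge\beta\int_{(0,1)}\frac{1-\lambda^2}{\lambda^2}\,e^{-\tau(1-\lambda)^2/\lambda}\,\rho_J(d\lambda).
\end{equation}
Since $\bar J(j)\asymp j^{-1-\alpha}$, we have $\rho_J\{1-\lambda\le t\}\lesssim t^{1+\alpha}$. So if $M$ is a large constant, then for large $j$ the regions $1-\lambda<(Mj)^{-1}$ and $1-\lambda>M/j$ together contribute at most half of $\bar J(j)$. The region between them thus has $\rho_J$-measure at least $cj^{-1-\alpha}$. Taking $j=\lceil\sqrt\tau\rceil$ in \eqref{eq:ellJ} proves the claim for large $\tau$, and monotonicity extends it to $\tau\ge1$.

Now \eqref{eq:CBF} gives $\Phi(u)\gtrsim u^{\alpha/2}$ for $u\le1$. Together with \eqref{eq:scaling} and Lemma~\ref{lem:iso}, this gives \eqref{eq:IR}.
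\end{proof}

\begin{remark}\label{rmk:limit}
We have used only Proposition~\ref{prop:input}, the lattice symmetry of $G$, and $G(x)\to0$. The first two properties pass to pointwise limits, as does the inequality \eqref{eq:Simon} below. So does the third, by the uniform bound \eqref{eq:IR} and the Riemann--Lebesgue lemma.
\end{remark}

\subsection{The resolvent}

For $0\le m\le1+1/c_0$, let $R_m$ be the inverse transform of $(m+\psi)^{-1}$ on $\Td$. Let $\mathsf R_m$ be the inverse transform of $(m+\Phi(|k|^2))^{-1}$ on $\R^d$. Both exist by \eqref{eq:IR}, since $d>\alpha\wedge2$. For $m=\chi^{-1}$, they are $G$ and $\mathsf G$.

\begin{proposition}\label{prop:res}
Uniformly in $m$ and in $x\in\Zd\setminus\{0\}$,
\begin{equation}\label{eq:res}
\mathsf R_m(x)\gtrsim\frac{|x|^{-d-\alpha}}{(m+\Phi(|x|^{-2}))^2},\qquad\qquad
\Big|\frac{R_m(x)}{\mathsf R_m(x)}-1\Big|\lesssim|x|^{\alpha-2+\eps}\,\Phi(|x|^{-2}).
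\end{equation}
\end{proposition}

\begin{proof}
The function $(m+\Phi)^{-1}$ is Stieltjes. It is therefore the Laplace transform of a measure $U$ on $[0,\infty)$, which consists of a possible atom at $0$ and a non-increasing density $U'(\tau)$. For $x\ne0$ we have $\mathsf R_m(x)=\int_0^\infty h_\tau(x)U'(\tau)\,d\tau$. By monotonicity,
\[
\frac1{m+\Phi(1/\tau)}=\int e^{-t/\tau}\,U(dt)\le U([0,\tau/4])\sum_{j\ge0}e^{-j/4}.
\]
The identity $-\frac d{du}(m+\Phi)^{-1}=\Phi'\,(m+\Phi)^{-2}$ says that $\tau\,U(d\tau)=U*U*(b\,\delta_0+\tau\ell(\tau)d\tau)$. We restrict both factors $U$ to $[0,\tau/4]$ and use that $\ell$ is non-increasing, to get
\[
U'(\tau)\ge\tfrac12\,\ell(\tau)\,U([0,\tau/4])^2\gtrsim\frac{\ell(\tau)}{(m+\Phi(1/\tau))^2}.
\]
Integrating against $h_\tau(x)$ over $|x|^2\le\tau\le2|x|^2$, and using Lemma~\ref{lem:ell}, we obtain the first bound.

For the second bound, we argue as in Lemma~\ref{lem:Gamma}. Near $k=0$,
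\[
\frac1{m+\psi}-\frac1{m+\Phi}=\frac{\Phi\,(1-e^D)}{(m+\psi)(m+\Phi)}.
\]
By \eqref{eq:scaling}, \eqref{eq:symbol} and \eqref{eq:D}, Lemma~\ref{lem:dyadic} applies to $\phi$ times this function, with
\[
w(r)=\frac{r^{2-\eps}\,\Phi(r^2)}{(m+\Phi(r^2))^2},\qquad a=\eps.
\]
The two terms containing $1-\phi$ contribute $O(|x|^{-d-4})$, because $m+\Phi(1)\asymp1$. Since $w(r)\gtrsim r^4$ for $r\le1$, we conclude that $|R_m(x)-\mathsf R_m(x)|\lesssim|x|^{-d}w(1/|x|)$. Dividing by the first bound completes the proof.
\end{proof}

\subsection{Conclusion of the proofs}

We need the following upper bound only when $\alpha\ge2$, and for Theorem~\ref{thm:near}. Its proof, in Section~\ref{sec:near}, does not use Theorems~\ref{thm:RW} and~\ref{thm:KL}.

\begin{proposition}\label{prop:upper}
Let $0<u\le1$. In both cases of Theorem~\ref{thm:near}, we have $\Phi(u)\lesssim u^{\alpha/2}$. For the $O(N)$ model with $N\le4$, $d\ge3$ and $\alpha>1$, we have $\Phi(u)\lesssim u^{1/2}$.
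\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:RW} and~\ref{thm:KL}]
If $\alpha<2$, we use $\Phi(|x|^{-2})\le1/c_0$. If $2\le\alpha<3$, then $d\ge3$ and we use Proposition~\ref{prop:upper}. In either case, for small $\eps$, the relative error in \eqref{eq:res} is $O(|x|^{-\zeta})$. So there is a constant $r_0$, \emph{independent of $m$}, such that
\begin{equation}\label{eq:far}
R_m(x)\ge\tfrac12\mathsf R_m(x)\gtrsim J(x)\qquad(|x|\ge r_0).
\end{equation}
Taking $m=\chi^{-1}$ gives \eqref{eq:KL}; for $|x|<r_0$ the lower bound follows from $G\ge c_0J$ and \eqref{eq:IR}. By Lemma~\ref{lem:ell}, the integral in \eqref{eq:Gamma} is at least $cJ(x)$, while the error there is $O(|x|^{-\zeta}J(x))$. After enlarging $r_0$, we thus have $\beta J+\Pi=-\Gamma\gtrsim J$ for $|x|\ge r_0$. Since $\Gamma\in\ell^1$ and $\Gamma*G=\delta$, equation \eqref{eq:lace} holds.

We now construct the walk. Let $\kappa\ge1$, $m=\chi^{-1}+\kappa^{-1}$ and $R=R_m$. Then
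\begin{equation}\label{eq:R}
\hat R=\frac{\kappa\hat G}{\kappa+\hat G},\qquad\hat G-\hat R=\frac{\hat G^2}{\kappa+\hat G},\qquad(\kappa+\hat G)(\kappa-\hat R)=\kappa^2.
\end{equation}
By \eqref{eq:IR} and dominated convergence, $\|G-R\|_\infty\to0$ as $\kappa\to\infty$, uniformly in $\beta$. We fix $\kappa$ so large that $R(0)\ge0$ and $R(x)\ge\frac12c_0J(x)$ for $0<|x|<r_0$. Together with \eqref{eq:far}, this gives $R\gtrsim J$ on all of $\Zd$.

Since $R\ge0$, we have $\sum_xR(x)=\sup\hat R=1/m\le\kappa$. Put $\Sigma=\sum_{x\ne0}R(x)$, so that $1\lesssim\Sigma\le\kappa-R(0)\le\kappa$, and define
\[
P(x)=\frac{R(x)\1_{x\ne0}}\Sigma,\qquad\mu=\frac\Sigma{\kappa-R(0)},\qquad A=\frac{\kappa^2}{\kappa-R(0)}.
\]
Then $P\gtrsim J$, $A\asymp1$, and $1-\mu=A/(\chi+\kappa)$. The last identity in \eqref{eq:R} becomes
\[
\hat G+\kappa=\frac A{1-\mu\hat P}.
\]
For $\mu<1$, this is \eqref{eq:RW}. For $\mu=1$, let $\mu'\uparrow1$ in the Fourier integral for $S_{\mu'}$, whose integrand is dominated by the integrable function $2/(1-\hat P)$.

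To bound $P$ from above, we apply Lemma~\ref{lem:dyadic} to $m^2(\hat R_m-m^{-1})=-m\psi/(m+\psi)$, with $w(r)=\Phi(r^2)$. For every $m>0$ in our range, this gives
\begin{equation}\label{eq:Rupper}
|R_m(x)|\lesssim m^{-2}\,|x|^{-d}\,\Phi(|x|^{-2})\qquad(x\ne0).
\end{equation}
The bound on $P$ follows, because $m\ge\kappa^{-1}$.

Finally, let $d=1$. Any two distinct sites are then mirror images of each other, so Proposition~\ref{prop:Pi} gives $-\Gamma(x)\ge\beta J(x)$ for all $x\ne0$. Also $\Gamma(0)\asymp1$ and $\sum_x\Gamma(x)=\chi^{-1}$. So we can take $\kappa=0$, $A=1/\Gamma(0)$ and $\mu P=-A\,\Gamma\1_{x\ne0}$. The upper bound on $P$ is Lemma~\ref{lem:dyadic} applied to $\psi$.
\end{proof}

\section{Proof of Theorem~\ref{thm:near}}\label{sec:near}

For $\alpha<2$, the bounds \eqref{eq:symbol} and \eqref{eq:IR}, and Lemma~\ref{lem:dyadic} with $w(r)=r^{-\alpha}$, give
\begin{equation}\label{eq:Gupper}
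G(x)\lesssim|x|^{\alpha-d}\qquad(x\ne0).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:near} assuming Proposition~\ref{prop:upper}]
We have $\Phi(|x|^{-2})\asymp|x|^{-\alpha}$. Theorems~\ref{thm:RW} and~\ref{thm:KL} then give $P\asymp J$ and the lower bound in \eqref{eq:near}. The upper bound follows from \eqref{eq:Gupper}, and from \eqref{eq:Rupper} with $m=\chi^{-1}$ when $\chi<\infty$.
\end{proof}

It remains to prove Proposition~\ref{prop:upper}. We deduce it from the following criterion.

\begin{lemma}\label{lem:crit}
Let $0<a<2$. Suppose that for each integer $n\ge1$ there are a number $\chi_n\le\chi$ and functions $G_n,\Psi_n\ge0$, with $G_n$ supported in $\{|x_1|\le n\}$, such that
\begin{gather}
G\le G_n+\Psi_n*G,\label{eq:renew}\\
\|G_n\|_1\lesssim\chi_n,\qquad\|\Psi_n\|_1\lesssim\chi_nn^{-a},\qquad\sum_{z:\,|z_1|\ge t}\Psi_n(z)\lesssim\chi_nt^{-a}\quad(t\ge2n).\label{eq:hyp}
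\end{gather}
Suppose also that $\chi_n\le\eta n^a+C_\eta\hat G(e_1/n)$ for every $\eta>0$. Then $\Phi(u)\lesssim u^{a/2}$ for $u\le1$.
\end{lemma}

\begin{proof}
By \eqref{eq:scaling} and \eqref{eq:Phi}, it suffices to show that $\psi(e_1/r)\lesssim r^{-a}$ for integers $r\ge1$. Choose $c_1$ so that $\chi_n\le c_1n^a$ implies $\|\Psi_n\|_1\le\frac12$. In that case, since $G$ is bounded, iterating \eqref{eq:renew} gives $\chi\le2\|G_n\|_1$. Hence
\begin{equation}\label{eq:chin}
\chi_n\gtrsim\chi\wedge n^a\qquad(n\ge1).
\end{equation}

Suppose that $\chi<\infty$. Let $n=\lceil(\chi/c_1)^{1/a}\rceil$, so that $n^a\asymp\chi$ and $\|\Psi_n\|_1\le\frac12$. For $r\ge n$, let $\omega(x)=1\wedge(x_1/r)^2$. Since $\sqrt\omega$ is subadditive, $\omega(z+y)\le3\omega(z)+\frac32\omega(y)$. Summing \eqref{eq:renew} against $\omega$ gives
\[
\textstyle\sum\omega G\le\sum\omega G_n+3\chi\sum\omega\Psi_n+\frac34\sum\omega G.
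\]
By \eqref{eq:hyp} and $a<2$, we have $\sum\omega G_n\lesssim\chi(n/r)^2$ and $\sum\omega\Psi_n\lesssim(n/r)^2+\chi r^{-a}$. Also $(n/r)^2\lesssim\chi r^{-a}$. Therefore
\[
\chi-\hat G(e_1/r)\le2\textstyle\sum\omega G\lesssim\chi^2r^{-a}.
\]
If $\chi\le c_2r^a$ with $c_2$ small, then $r\ge n$ and $\hat G(e_1/r)\ge\chi/2$. Dividing the last display by $\chi\hat G(e_1/r)$ gives $\psi(e_1/r)\lesssim r^{-a}$.

If instead $c_2r^a<\chi\le\infty$, then $\chi_r\gtrsim r^a$ by \eqref{eq:chin}. The last hypothesis, with $\eta$ small, gives $\hat G(e_1/r)\gtrsim r^a$. So again $\psi(e_1/r)\lesssim r^{-a}$.
\end{proof}

\subsection{The $O(N)$ model}

\begin{proof}[Proof of Proposition~\ref{prop:upper} for $\alpha<1$, and of its second assertion]
Let $a=\alpha\wedge1$. For $N\le4$, the inequality of Simon \cite{Simo80} and Aizenman--Simon \cite{AS80} states that, if $B\ni0$ is finite and $x\notin B$, then
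\begin{equation}\label{eq:Simon}
G(x)\le\beta\sum_{y\in B,\,z\notin B}G(y)\,J(z-y)\,G(x-z).
\end{equation}
We take $B=\{|y|\le t\}$ and average over $t\in[0,n]$. This gives \eqref{eq:renew} with
\[
G_n=G\1_{|x|\le n},\qquad\Psi_n(z)=\beta\sum_{|y|\le n}G(y)\,J(z-y)\Big(1\wedge\frac{|z-y|}n\Big).
\]
Since $\alpha\ne1$, the bounds \eqref{eq:hyp} hold with $\chi_n=\|G_n\|_1$. By Poisson summation,
\[
\chi_n\lesssim\sum_xG(x)e^{-|x|^2/n^2}\lesssim n^d\int_{\Td}\hat G(k)\,e^{-n^2|k|^2/4}\,dk.
\]
Lemma~\ref{lem:iso} and \eqref{eq:scaling} give $\hat G(k)\lesssim\hat G(e_1/n)\,(1\vee(n|k|)^{-2})$. If $d\ge3$, it follows that $\chi_n\lesssim\hat G(e_1/n)$. If $\alpha<1$, we use this bound for $|k|\ge t/n$ and \eqref{eq:IR} for $|k|<t/n$, where $t\le1$. We get $\chi_n\lesssim t^{d-\alpha}n^\alpha+t^{-2}\hat G(e_1/n)$. In both cases Lemma~\ref{lem:crit} applies.
\end{proof}

\subsection{The Ising model with $d\ge2\alpha$}

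We adapt to long-range couplings the reflection argument of Duminil-Copin and Panis \cite{DP25}. We use the following form of the Simon--Lieb inequality \cite{Lieb80}. Let $G^{I}$ and $G^{I'}$ be zero-field Ising two-point functions on a finite set, with couplings $0\le I'\le I$. Then
\begin{equation}\label{eq:SL}
G^I(0,x)\le G^{I'}(0,x)+\sum_{y,z}G^{I'}(0,y)\,(I-I')_{yz}\,G^I(z,x).
\end{equation}
To see this, split each edge into two parallel edges, with couplings $I'$ and $I-I'$. Consider pairs consisting of a current on all edges with sources $0,x$ and a sourceless current on the $I'$-edges. By the switching lemma \cite[Lemma~2.2]{ADS15}, $G^I(0,x)-G^{I'}(0,x)$ is the normalised weight of those pairs in which the $I'$-edges do not connect $0$ to $x$. In such a pair, an occupied edge $yz$ of the second kind leaves the $I'$-cluster of $0$. Lowering its current by one, and switching the sources $0,y$, gives \eqref{eq:SL}.

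Let $\theta$ be the reflection in a coordinate mirror that contains no lattice point. Let $\Lambda=\theta\Lambda$ be finite, and let $V=\Lambda\cap H$. For distinct $y,z\in V$, put $I^\theta_{yz}=\beta J(y-z)-K_{yz}$. This is non-negative, by the monotonicity of $J$. For $T\subset V$, let $G_T$ be the Ising two-point function on $T$ with couplings $I^\theta$, extended by zero.

\begin{lemma}\label{lem:fold}
There is a random set $T\subset V$ such that, for all $x,y,z\in V$,
\[
\E\,G_T(x,y)=\langle\sigma_x\sigma_y\rangle_\Lambda-\langle\sigma_x\sigma_{\theta y}\rangle_\Lambda,\qquad
\E\big[G_T(x,y)\1_{z\notin T}\big]\le\langle\sigma_z\sigma_{\theta z}\rangle_\Lambda\;\E\,G_T(x,y).
\]
\end{lemma}

\begin{proof}
Write $\sigma'_y=\sigma_{\theta y}$. Up to a constant, the Boltzmann weight is $\prod_{\{y,z\}\subset V}(1+f_{yz})\prod_{(y,z)\in V^2}(1+g_{yz})$, where
\[
f_{yz}=e^{I^\theta_{yz}(\sigma_y\sigma_z+\sigma'_y\sigma'_z)}-1,\qquad
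g_{yz}=e^{K_{yz}(\sigma_y+\sigma_y')(\sigma_z+\sigma_z')/2}-1.
\]
Both are polynomials in the spins with non-negative coefficients. Expanding the products and summing over the spins therefore gives a probability measure on pairs $(F,F')$, where $F$ indexes the chosen factors $f$ and $F'$ the chosen factors $g$. Let $T$ be the set of vertices that $F$ does not connect to an endpoint of a pair in $F'$.

The factor $f_{yz}$ vanishes unless $\sigma_y\sigma_y'=\sigma_z\sigma_z'$, and $g_{yz}$ vanishes unless both of these products equal $1$. So $\sigma=\sigma'$ on $V\setminus T$ in every non-zero term. For given $T$, the sum over the edges of $F$ inside $T$ produces two independent Ising models on $T$ with couplings $I^\theta$. Inserting $\frac12(\sigma_x-\sigma_x')(\sigma_y-\sigma_y')$ gives the first identity. Inserting $\sigma_z\sigma_z'$ gives
\begin{equation}\label{eq:notT}
\mathbb P(z\notin T)=\langle\sigma_z\sigma_{\theta z}\rangle_\Lambda.
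\end{equation}

We can also compute $\E\,G_T(x,y)$ by inserting $\sigma_x\sigma_y\1_{x\in T}$. All terms are then non-negative, and they vanish unless $y$ belongs to the $F$-cluster $C$ of $x$. For given $C$, the sum outside $C$ is the same expansion for the set $\Lambda\setminus(C\cup\theta C)$. By \eqref{eq:notT}, the condition $z\notin T$ multiplies this sum by $\1_{z\notin C}\langle\sigma_z\sigma_{\theta z}\rangle_{\Lambda\setminus(C\cup\theta C)}$. Griffiths' inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper} in case (b) of Theorem~\ref{thm:near}]
Let $\beta<\beta_c$. Let $\theta_\pm$ be the reflections in $\{x_1=\pm(n+\frac12)\}$, and let $H_\pm$ be the sides containing $0$. Take random sets $T_\pm$ from Lemma~\ref{lem:fold}, in large volumes $\Lambda_\pm$.

We apply \eqref{eq:SL} in a finite set $\Lambda_0\subset\Lambda_+\cap\Lambda_-$, with $I=\beta J$, and with $I'=I^{\theta_+}\wedge I^{\theta_-}$ on $T_+\cap T_-$ and $I'=0$ elsewhere. If $0\notin T_+\cap T_-$, we use the trivial bound $G^I\le G$ instead; by \eqref{eq:notT}, this event has probability at most $2G((2n+1)e_1)$. On the complementary event, Griffiths' inequality gives $G^{I'}(0,y)\le G_{T_\pm}(0,y)\1_{|y_1|\le n}$. We take expectations, let $\Lambda_\pm\uparrow\Zd$, and then let $\Lambda_0\uparrow\Zd$. This gives \eqref{eq:renew} with $G_n=Q_-$ and
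\[
\Psi_n(z)=2G((2n+1)e_1)\,\delta_{0,z}+\sum_\pm\sum_{y\ne z}Q_\pm(y)\,\mathcal V_\pm(y,z),\qquad Q_\pm(y)=\big(G(y)-G(\theta_\pm y)\big)\1_{|y_1|\le n},
\]
where
\[
\mathcal V_\pm(y,z)=\begin{cases}\beta J(y-\theta_\pm z)+\beta J(y-z)\,G(z-\theta_\pm z)&(z\in H_\pm),\\ \beta J(y-z)&(z\notin H_\pm).\end{cases}
\]

We verify \eqref{eq:hyp} with $a=\alpha$ and $\chi_n=\hat G(e_1/n)\ge c_0$. By \eqref{eq:Gupper} and $d\ge2\alpha$, we have $G(x)\lesssim|x|^{-\alpha}$. This takes care of the first term of $\Psi_n$. By symmetry, it remains to consider $\theta_-$.

Put $j=y_1+n+1\in\{1,\dots,2n+1\}$, so that $y$ is at distance $j-\frac12$ from the mirror. Treating $|z-y|\ge j/2$ and $|z-y|<j/2$ separately, we find that $\sum_z\mathcal V_-(y,z)\lesssim j^{-\alpha}$. Since $\chi<\infty$, the representation \eqref{eq:moment} holds for the plane sums of $G$ (that is, with $q=0$ and $t=0$), with $\varrho$ on $[0,1)$. Write $\xi=1-\lambda$. The sum of $Q_-$ over the plane with index $j$ is
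\[
\int\big(\lambda^{|n+1-j|}-\lambda^{n+j}\big)\varrho(d\lambda)\le\int\lambda^{|n+1-j|}\,(1\wedge2j\xi)\,\varrho(d\lambda).
\]
We claim that
\[
\sum_{j=1}^{2n+1}j^{-\alpha}\,\lambda^{|n+1-j|}\,(1\wedge2j\xi)\lesssim n^{-\alpha}\,(\xi n^2\wedge\xi^{-1})\lesssim n^{-\alpha}\,\mathcal P_\lambda(1/n).
\]
Indeed, the sum is $O(\xi n^{2-\alpha})$ because $\alpha<2$. Also, the terms with $j\ge n/2$ contribute $O(n^{-\alpha}\xi^{-1})$, and the others contribute $O(e^{-\xi n/2}\xi n^{2-\alpha})=O(n^{-\alpha}\xi^{-1})$. The last inequality follows from \eqref{eq:Poisson}.

Integrating against $\varrho$ gives $\sum_yj^{-\alpha}Q_-(y)\lesssim n^{-\alpha}\chi_n$. This yields both $\|\Psi_n\|_1\lesssim n^{-\alpha}\chi_n$ and $\|Q_\pm\|_1\lesssim\chi_n$. The tail bound in \eqref{eq:hyp} then follows from $\mathcal V_\pm(y,z)\le2\beta J(y-z)$. Lemma~\ref{lem:crit} gives $\Phi(u)\lesssim u^{\alpha/2}$.

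For $\beta<\beta_c$ we now have $\hat G(k)\gtrsim(\chi^{-1}+|k|^\alpha)^{-1}$. As $\beta\uparrow\beta_c$, the functions $G$ and the numbers $\chi$ increase to their critical values, with $\chi=\infty$ at $\beta_c$ \cite{Simo80}, and the measures $\hat G\,dk$ converge weakly. So $\hat G(k)\gtrsim|k|^{-\alpha}$ at $\beta_c$, which is the desired bound on $\Phi$ there.
\end{proof}

\appendix
\section{Separately holomorphic functions}

The following is a bounded case of the flat tube theorem of Malgrange and Zerner, which is familiar from \cite{OS75}.

\begin{lemma}\label{lem:tube}
Let $f:\R^2\to\R$ be continuous. Suppose that, when either variable is fixed and real, $f$ extends holomorphically in the other to $\{|\Im t|<\pi/2\}$, with $|\Im f|\le\pi$. Then $f$ extends holomorphically to $\mathcal T=\{|\Im t_1|+|\Im t_2|<\pi/2\}$, with $|\Im f|\le\pi$.
\end{lemma}

\begin{proof}
Let $g=e^{\pm if}$. Its extensions in each variable are bounded by $e^\pi$. By shifting one contour at a time, we see that the Fourier transform of $g(t)e^{-t_1^2-t_2^2}$ is $O(e^{-a(|\xi_1|\vee|\xi_2|)})$ for every $a<\pi/2$. Fourier inversion extends $g$ holomorphically to $\mathcal T$.

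The same argument applies to $1/(g-w)$ whenever $|w|>e^\pi$. So the extension of $g$ omits every such $w$, and it is bounded by $e^\pi$. The extensions of $e^{if}$ and $e^{-if}$ have product $1$. Since $\mathcal T$ is convex, we can take a holomorphic logarithm, and this gives the required extension of $f$.
\end{proof}

\end{document}
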